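\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\p}{\partial}
\newcommand{\ip}{\mathbin{\lrcorner}}

\title[The Euler equations on rough domains]{Local well-posedness of the incompressible Euler equations on rough and Sobolev-class domains, and the sharp condition on the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

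\begin{document}
\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The main results}
Let $\Omega$ be a bounded domain in $\R^n$, $n\ge2$, or a domain that is periodic in some directions and bounded in the others. Let $N$ be its outward unit normal. We study the incompressible Euler equations
\begin{equation}\label{euler}
\p_tu+u\cdot\nabla u+\nabla p=0,\quad \dv u=0\quad\text{in }\Omega,\qquad u\cdot N=0\quad\text{on }\p\Omega,\qquad u(0)=u_0 .
\end{equation}
At each time the velocity solves the Hodge-type system $\curl u=\omega$, $\dv u=0$, $u\cdot N=0$, so in general it is no more regular than $N$. If $\p\Omega$ is only of class $C^{1,\alpha}$, then $\nabla u$ can be unbounded even when $\omega$ is smooth. The vortex-stretching term is then unbounded, and the classical existence theory does not apply. We show that \eqref{euler} is nevertheless locally well-posed whenever
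\begin{equation}\label{SD}
\int_0^1\frac{\mu_\Omega(r)^2}{r^2}\,dr<\infty,\qquad
\mu_\Omega(r):=\sup_{x,y\in\p\Omega,\ |x-y|\le r}|N(x)-N(y)|,
\end{equation}
and that in three dimensions this condition on the modulus of continuity is sharp.

Let $L^2_\sigma$ be the space of divergence-free fields in $L^2(\Omega)$ that are tangent to $\p\Omega$. A \emph{bounded-vorticity solution} on $[0,T]$ is a distributional solution $u\in C([0,T];L^2_\sigma)$ of \eqref{euler} with $\curl u\in L^\infty((0,T)\times\Omega)$. Let $\D$ be the space of functions of Dini mean oscillation (Section \ref{ss:spaces}). It lies in $C(\overline\Omega)$ and contains every H\"older space. We work in either of two settings:
\begin{itemize}
\item[(A)] $\Omega$ satisfies \eqref{SD}, and $\X=\D$;
\item[(B)] $\Omega$ is of class $C^{1,\alpha}$ with $\frac12<\alpha<1$, and $\X=C^\gamma(\overline\Omega)$ with $0<\gamma\le2\alpha-1$.
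\end{itemize}

\begin{theorem}\label{T1}
Assume {\rm(A)} or {\rm(B)}. There are constants $c,C>0$, depending only on $\Omega$ and $\X$, with the following properties. Let $u_0\in L^2_\sigma$ with $\omega_0=\curl u_0\in\X$, and set $R_0=\|u_0\|_{L^2}+\|\omega_0\|_\X$ and $T=c/R_0$.
\begin{enumerate}
\item There is a bounded-vorticity solution $u$ on $[0,T]$ with $\|\curl u(t)\|_\X\le CR_0$. Its flow maps $X(t)$ are volume-preserving $C^1$-diffeomorphisms of $\overline\Omega$, and $\|DX(t)\|_\X\le C$.
\item Every bounded-vorticity solution $u'$ satisfies, on the common interval of existence,
$$
\|u(t)-u'(t)\|_{L^2}\le C\|u_0-u'(0)\|_{L^2}\exp\Big(C\int_0^t\|\curl u'\|_{L^\infty}ds\Big).
$$
In particular, $u$ is the only bounded-vorticity solution with data $u_0$.
\item In setting {\rm(B)}, if the maximal time $T^*$ of existence with vorticity in $\X$ is finite, then $\int_0^{T^*}\|\curl u\|_{L^\infty}\,dt=\infty$.
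\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{SD} says that $N$ lies in the Besov space $B^{1/2}_{\infty,2}$. Since $H^{(n+1)/2}(\R^n)\subset B^{1/2}_{\infty,2}(\R^n)$, it holds if $\Omega$ is the image of a smooth domain under an $H^s$-diffeomorphism with $s\ge(n+3)/2$. In $\R^3$ this covers every $H^{k+1}$-domain with an integer $k>3/2$, the class on which Cheng and Shkoller \cite{CS} solved the curl-divergence system. For $k=2$ their estimate gives $u\in H^2(\Omega)$, which does not imply a Lipschitz bound.
\end{remark}

\begin{remark}
For $n=2$ the vorticity is transported, so in setting (B) the solution and its $C^{1,\gamma}$ flow exist for all time.
\end{remark}

Theorem \ref{T1} rests on a bilinear estimate for the curl-divergence system. Let $\rho$ solve $-\Delta\rho=1$ in $\Omega$ with $\rho=0$ on $\p\Omega$. Let $\V$ be the space of fields $v\in L^2(\Omega)$ such that
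$$
\curl v\in\X,\qquad \dv v\in\X,\qquad v\cdot N=\frac{c_v}{|\nabla\rho|}\ \text{ on }\p\Omega\ \text{ for some constant }c_v,
$$
with $\|v\|_\V=\|v\|_{L^2}+\|\curl v\|_\X+\|\dv v\|_\X$. Tangent fields are those with $c_v=0$.

\begin{theorem}\label{T2}
Assume {\rm(A)} or {\rm(B)}. For all $u,v\in\V$, the Lie bracket $[u,v]=u\cdot\nabla v-v\cdot\nabla u$ belongs to $\X$, and
$$
\|[u,v]\|_\X\le C\|u\|_\V\|v\|_\V .
$$
\end{theorem}

\begin{remark}
Each of the two terms in the bracket is in general unbounded. The theorem says that all fields in $\V$ are rough in the same way. When the deformation of the fluid is measured against a fixed frame taken from $\V$, the bracket replaces $\nabla u$, and the stretching rate becomes bounded.
\end{remark}

Our last theorem shows what happens when \eqref{SD} fails. Regular moduli are defined in Section \ref{ss:domains}; they include $r^\alpha$ for $0<\alpha<1$, and its products with powers of $\log(1/r)$ near $r=0$.

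\begin{theorem}\label{T3}
Let $n=3$.
\begin{enumerate}
\item Let $\mu$ be a regular modulus with $\int_0^1\mu(r)^2r^{-2}dr=\infty$, for example $\mu(r)=r^{1/2}$. There are a periodic channel $\Omega$ with $\mu_\Omega\le C\mu$, and $u_0\in L^2_\sigma$ with $\curl u_0=(0,-\cos x_1,0)$, such that \eqref{euler} has no bounded-vorticity solution on any interval $[0,T]$, $T>0$.
\item Let $0<\alpha<\frac12$. There are a bounded $C^{1,\alpha}$-domain $\Omega\subset\R^3$ diffeomorphic to a ball, a point $P\in\p\Omega$, and a tangent vector $\tau$ at $P$, such that the same conclusion holds for every $u_0\in L^2_\sigma$ with
$$
\omega_0\in C(\overline\Omega),\qquad u_0(P)\cdot\tau\ne0,\qquad \omega_0(P)\cdot N(P)\neq0 .
$$
There are such data with $\omega_0\in C^\infty(\overline\Omega)$.
\end{enumerate}
\end{theorem}

Thus, for a regular modulus $\mu$, smooth vorticity launches a bounded-vorticity solution in every three-dimensional domain with $\mu_\Omega\le C\mu$ if and only if $\int_0^1\mu^2r^{-2}dr<\infty$. On the H\"older scale, the condition is exactly $\alpha>\frac12$. The example at the endpoint is periodic, and we make no claim about $H^s$-domains in $\R^3$ with $\frac52<s<3$.

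\begin{remark}
Here is a heuristic reading of \eqref{SD}. Ripples of wavelength $r$ and slope $\mu(r)$ create a strain of size $\mu(r)/r$, which oscillates along particle paths and averages out. What survives is a second-order drift of size $\mu(r)^2$ across a layer of thickness $r$. Condition \eqref{SD} asks that the resulting shears $\mu(r)^2/r$ be summable over dyadic scales.
\end{remark}

\subsection{Outline of the paper}
Section \ref{s:prelim} fixes notation and states some preliminary lemmas, which are proved in Appendix \ref{app}. Section \ref{s:elliptic} contains three elliptic estimates. We combine them in Section \ref{s:T2} to prove Theorem \ref{T2}. In Section \ref{s:T1} we construct the frame and prove Theorem \ref{T1}. Section \ref{s:T3} proves Theorem \ref{T3}.

\subsection{A brief history of prior results}
Local well-posedness in smooth bounded domains is due to Ebin \& Marsden \cite{EM}, Bourguignon \& Brezis \cite{BB}, and Temam \cite{Te}; see Koch \cite{Ko} for H\"older and Dini classes. Ferrari \cite{Fe} carried the criterion of Beale, Kato \& Majda \cite{BKM} over to such domains. Cheng \& Shkoller \cite{CS}, with moving fluid boundaries in view, extended the curl-divergence estimates to Sobolev-class domains. Elgindi \& Jeong \cite{EJ} treated axisymmetric flows in certain domains with corners. To our knowledge, every earlier local well-posedness theorem for general three-dimensional flows in a domain with a wall requires enough boundary regularity for the velocity to be Lipschitz.

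More is known in the plane, where there is no vortex stretching. G\'erard-Varet \& Lacave \cite{GL} proved existence of weak solutions in very general domains. Yudovich's uniqueness theorem \cite{Yu} was extended to acute corners by Lacave, Miot \& Wang \cite{LMW}, and to vorticity that is constant near a rough boundary by Han \& Zlato\v s \cite{HZ}. Thresholds for the propagation of regularity in sectors were recently found by Choi \cite{Choi} and Guo \cite{Guo}.

The closest work is that of Agrawal \& Nahmod \cite{AN}. They proved uniqueness of bounded-vorticity solutions in simply connected planar $C^{1,\alpha}$-domains whose boundary is in $H^{3/2}$, and so for all $\alpha>\frac12$. The exponent $\frac12$ first appears there, together with the idea that a change of variables can hide the roughness of the velocity. Their change of variables is built from the Riemann map, and is specific to two dimensions. A variant of it appears in Section \ref{s:T3}.

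Several of our tools are adapted from elsewhere. Lemma \ref{L:young} is a version, localized at the boundary, of Young's integral \cite{Yo} and Bony's paraproduct \cite{Bo}. Lemma \ref{L:conj} is modeled on the Hardy--Littlewood theorem for conjugate harmonic functions. Street \& Yao \cite{SY} showed that rough vector fields with regular brackets become more regular in suitable coordinates, and Chemin \cite{Ch} used families of vector fields to study vortex patches. The drift described above goes back to Darwin \cite{Da}. Flows that are independent of one variable, as in Section \ref{ss:channel}, are a standard source of loss of regularity \cite{BT}.

\section{Notation and Preliminary Results}\label{s:prelim}
Repeated indices are summed. We regard $\omega=\curl v$ as the matrix $\omega_{kj}=\p_kv_j-\p_jv_k$, and write $(u\ip\omega)_j=u_k\omega_{kj}$ and $\omega(u,w)=(u\ip\omega)\cdot w$. For $n=3$, $u\ip\omega$ is the cross product of the vorticity vector with $u$. We have
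\begin{equation}\label{ids}
u\cdot\nabla v=u_k\nabla v_k+u\ip\curl v,\qquad \Delta v_j=\p_k(\curl v)_{kj}+\p_j\dv v .
\end{equation}
Let $\PP$ be the orthogonal projection onto $L^2_\sigma=(\nabla H^1(\Omega))^\perp$, the closure of the smooth, compactly supported, divergence-free fields. Let $\QQ$ be the orthogonal projection onto $\nabla H^1_0(\Omega)$. It annihilates every divergence-free field in $L^2$. For bounded-vorticity solutions, \eqref{euler} is equivalent to
\begin{equation}\label{eulerP}
\p_tu+\PP(u\ip\curl u)=0,\qquad u(0)=u_0 .
\end{equation}

\subsection{$C^{1,\mu}$-domains}\label{ss:domains}
A \emph{domain} is a connected open subset $\Omega$ of a flat torus $\T^n$, lying on one side of a nonempty $C^1$ boundary. Taking some or all of the periods large gives the domains of the Introduction. We put $\delta(x)=\operatorname{dist}(x,\p\Omega)$.

A function $\mu:(0,1]\to(0,\infty)$ is a \emph{regular modulus} if $\mu(r)/r^{\theta_1}$ is nondecreasing and $\mu(r)/r^{\theta_2}$ is nonincreasing, for some $0<\theta_1\le\theta_2<1$. We extend it by $\mu(1)$ for $r>1$. Then $\int_0^r\mu(t)\,dt/t\le C\mu(r)$ for $r\le1$. We write $C^\mu$ for the functions with modulus of continuity $O(\mu)$, and say that $\Omega$ is of class $C^{1,\mu}$ if $\mu_\Omega\le C\mu$.

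\begin{lemma}\label{L:mod}
If \eqref{SD} holds, then $\Omega$ is of class $C^{1,\mu}$ for a regular modulus with $\mu(r)\le Cr^{1/2}$ and $\int_0^1\mu^2r^{-2}dr<\infty$.
\end{lemma}

\subsection{Spaces defined by mean oscillation}\label{ss:spaces}
Set
$$
\Theta_f(r)=\sup_{x\in\overline\Omega}\ \inf_{c}\Big(\frac1{|\Omega\cap B_r(x)|}\int_{\Omega\cap B_r(x)}|f-c|^2\Big)^{1/2}.
$$
We use spaces $\Y$ with norms of the form $\|f\|_\Y=\|f\|_{L^\infty}+\|\Theta_f\|_*$. There are two choices:
$$
\|\vartheta\|_*=\int_0^1\vartheta(r)\,\frac{dr}r\quad(\Y=\D),\qquad
\|\vartheta\|_*=\sup_{0<r\le1}\frac{\vartheta(r)}{\nu(r)}\quad(\Y=C^\nu,\ \nu\text{ regular}).
$$
We recall from Spanne \cite{Sp} that $\Theta_f(2r)$ is comparable to $\Theta_f(r)$, and that $f$ has modulus of continuity at most $C\int_0^r\Theta_f(t)\,dt/t$. Hence $\D\subset C(\overline\Omega)$, and the second norm is equivalent to the usual norm of $C^\nu(\overline\Omega)$.

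\subsection{Basic inequalities}
Fix $\theta<1$ larger than the exponent $\theta_2$ of every modulus in use, and define
$$
\K\vartheta(r)=\int_0^1\vartheta(t)\min\big\{(t/r)^{1/2},(r/t)^{\theta}\big\}\,\frac{dt}t .
$$

\begin{lemma}\label{L:basic}
\begin{enumerate}
\item $\Theta_{fg}\le \|f\|_{L^\infty}\Theta_g+\|g\|_{L^\infty}\Theta_f$. In particular, $\Y$ is an algebra.
\item If $X:\Omega\to\Omega$ is a volume-preserving bijection with Lipschitz constant $K\ge1$, then $\|f\circ X\|_\Y\le CK^n\|f\|_\Y$.
\item $\|\K\vartheta\|_*\le C\|\vartheta\|_*$.
\item The norm of $\Y$ is lower semicontinuous under weak convergence in $L^2$.
\end{enumerate}
\end{lemma}

The next lemma is a Schauder estimate of a known type; compare \cite{DEK}.

\begin{lemma}\label{L:schauder}
Let $\mu$ be regular and let $\Omega$ be of class $C^{1,\mu}$.
\begin{enumerate}
\item If $\Y=\D$, or $\Y=C^\nu$ with $\mu\le C\nu$, then $\|\QQ f\|_\Y\le C\|f\|_\Y$.
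\item If $q\in H^1(\Omega)$ is harmonic and $\p_Nq=k\in C^\mu(\p\Omega)$, then $\|\nabla q\|_{C^\mu}\le C\|k\|_{C^\mu}$.
\end{enumerate}
\end{lemma}

\section{Elliptic Estimates on $C^{1,\mu}$-Domains}\label{s:elliptic}

\subsection{The curl-divergence system}
The first estimate does not require \eqref{SD}.

\begin{proposition}\label{P:divcurl}
Let $\mu$ be regular and let $\Omega$ be of class $C^{1,\mu}$.
\begin{enumerate}
\item $\nabla\rho\in C^\mu(\overline\Omega)$, $\rho$ is comparable to $\delta$, and $|\nabla\rho|>0$ on $\p\Omega$.
\item For $v\in L^2(\Omega)$,
$$
\|v\|_{C^\mu}\le C\big(\|v\|_{L^2}+\|\curl v\|_{L^\infty}+\|\dv v\|_{L^\infty}+\|v\cdot N\|_{C^\mu(\p\Omega)}\big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Since $\overline\Omega\ne\T^n$, there is a smooth field $f$ with $\dv f=-1$ in $\Omega$. Then $\nabla\rho=\QQ f$, and Lemma \ref{L:schauder} applies. The bound $\rho\ge c\,\delta$ is Hopf's lemma, which holds in $C^{1,\theta_1}$-domains \cite{Wi}.

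(2) Let $L$ be the sum of the norms on the right. By \eqref{ids} and interior estimates, $|v|\le CL$ on each fixed compact subset of $\Omega$. Reflection along the integral curves of a smooth transversal field is a $C^1$ involution of a collar of $\p\Omega$ that fixes $\p\Omega$. Extend the $1$-form $v$ by pulling it back under this involution, and cut it off away from $\overline\Omega$. The tangential traces agree, so the extension has curl bounded by $CL$ on $\T^n$.

By the Hodge decomposition on $\T^n$, the extension is the sum of a gradient and a divergence-free field $\bar v$ with log-Lipschitz norm at most $CL$. Adding a log-Lipschitz gradient to $\bar v$, we arrange that $\dv\bar v=\dv v$ in $\Omega$. Then $v=\bar v+\nabla q$ in $\Omega$, where $q$ is harmonic and $\p_Nq=v\cdot N-\bar v\cdot N$. Lemma \ref{L:schauder}(2) completes the proof.
\end{proof}

From here to the end of Section \ref{s:T1} we assume (A) or (B). We take $\mu$ from Lemma \ref{L:mod} in the first case and $\mu(r)=r^\alpha$ in the second, and $\|\cdot\|_*$ refers to $\X$. In both cases
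\begin{equation}\label{mu}
\mu(r)\le Cr^{1/2},\qquad \|\mu\|_*+\|\mu(r)^2/r\|_*<\infty,\qquad \int_0^1\frac{\mu(r)^2}{r^2}\,dr<\infty .
\end{equation}
In particular, $C^\mu\subset\X$.

\subsection{Products of the form $f\nabla g$}
Let $\mathcal H$ be the space of $f\in C^\mu(\overline\Omega)$ such that $\Delta f=\dv F$ in $\Omega$ for some $F\in L^\infty$, with norm $\|f\|_{C^\mu}+\inf\|F\|_{L^\infty}$. The divergence theorem gives $|c_v|\le C\|v\|_\V$. So, by Proposition \ref{P:divcurl} and \eqref{ids}, the components of $v\in\V$ lie in $\mathcal H$, with norm at most $C\|v\|_\V$. The components of $\nabla\rho$ also lie in $\mathcal H$. Caccioppoli's inequality on the balls of a Whitney covering gives
\begin{equation}\label{H1}
\int_\Omega|\nabla f|^2\le C\|f\|_{\mathcal H}^2\int_\Omega\Big(1+\frac{\mu(\delta)^2}{\delta^2}\Big)\le C\|f\|_{\mathcal H}^2 .
\end{equation}

\begin{lemma}\label{L:young}
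If $f,g\in\mathcal H$, then $f\nabla g=A+\nabla Q$ in $\Omega$, where $Q\in H^1(\Omega)$ and
$$
\|A\|_\X+\|\nabla Q\|_{L^2}\le C\|f\|_{\mathcal H}\|g\|_{\mathcal H}.
$$
\end{lemma}

\begin{proof}
Assume that both norms equal $1$, and extend $f$ and $g$ to functions in $C^\mu(\T^n)$. Let $\eta$ be a radial mollifier supported in the unit ball, and write $f_t=\eta_t*f$ and $\dot f_t=\p_tf_t$. Then
$$
|\dot f_t|+|\nabla f_t|+t|\nabla\dot f_t|+t|\nabla^2f_t|\le C\mu(t)/t .
$$
Away from the boundary there is a better bound. The function $\zeta(x)=\int_{|x|}^\infty s\eta(s)\,ds$ is smooth and supported in the unit ball, and $\p_t\eta_t=t\Delta\zeta_t$, where $\zeta_t=t^{-n}\zeta(\cdot/t)$. Where $\delta>t$ we therefore have $\dot f_t=t\,\p_k\zeta_t*F_k$, and so $|\dot f_t|\le C$. The same bounds hold for $g$. Hence $A_t=\dot g_t\nabla f_t-\dot f_t\nabla g_t$ satisfies, in $\Omega$,
\begin{equation}\label{At}
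|A_t|\le C\frac{\mu(t)^2}{t^2}\mathbf 1_{\{\delta\le t\}}+C\frac{\mu(t)}t,\qquad |\nabla A_t|\le C\frac{\mu(t)^2}{t^3}.
\end{equation}

Integrate the identity $\p_t(f_t\nabla g_t)=\nabla(f_t\dot g_t)-A_t$ over $0<t<1$. This gives $f\nabla g=A+\nabla Q$, with
$$
A=(f_t\nabla g_t)\big|_{t=1}+\int_0^1A_t\,dt,\qquad Q=-\int_0^1f_t\dot g_t\,dt .
$$
Both integrals converge uniformly by \eqref{mu}, and $f_t\nabla g_t\to f\nabla g$ in $L^2_{\rm loc}(\Omega)$ as $t\to0$. Thus $A$ is bounded, and $\nabla Q\in L^2$ by \eqref{H1}.

To estimate $\Theta_A(r)$, use the second bound in \eqref{At} for $t\ge r$ and the first for $t<r$. The set $\{\delta\le t\}$ occupies a fraction at most $Ct/r$ of $\Omega\cap B_r(x)$. Minkowski's inequality then gives
$$
\Theta_A(r)\le C\mu(r)+C\int_0^1\frac{\mu(t)^2}{t}\min\Big\{\Big(\frac tr\Big)^{1/2},\frac rt\Big\}\frac{dt}t\le C\mu(r)+C\K\big(\mu(t)^2/t\big)(r).
$$
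We conclude by \eqref{mu} and Lemma \ref{L:basic}(3).
\end{proof}

\subsection{Harmonic functions with one regular derivative}

\begin{lemma}\label{L:conj}
Let $h\in H^1(\Omega)$ be harmonic, and suppose that $g=\nabla\rho\cdot\nabla h\in\X$. Then $\|\nabla h\|_\X\le C(\|g\|_\X+\|\nabla h\|_{L^2})$.
\end{lemma}

\begin{proof}
Assume that $\|g\|_\X+\|\nabla h\|_{L^2}=1$, and put $M_j(r)=\sup_{\delta\ge r}|\nabla^jh|$. By Proposition \ref{P:divcurl}(1), there are $c,r_0>0$ with the following property. If $\delta(x)\le r_0$ and $e=\nabla\rho(x)$, then
$$
\delta(x+se)\ge 2c\,(\delta(x)+s)\qquad\text{for }0\le s\le r_0 .
$$
On the ball of radius $t=c(\delta(x)+s)$ about $x+se$, the harmonic function $e\cdot\nabla h$ differs from $g$ by at most $C\mu(t)M_1(t)$. Interior estimates give
$$
|\nabla^2(e\cdot\nabla h)(x+se)|\le Ct^{-2}\big[\Theta_g(t)+\mu(t)M_1(t)\big].
$$
Integrating in $s$, we obtain
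\begin{equation}\label{M2}
M_2(r)\le C+C\int_{cr}^1\big[\Theta_g(t)+\mu(t)M_1(t)\big]\frac{dt}{t^2}.
\end{equation}
A second integration along the same segments gives
$$
M_1(r)\le C+C\int_{c^2r}^1\mu(t)M_1(t)\,\frac{dt}t .
$$
Initially $M_1(r)\le Cr^{-n/2}$, and $\mu(t)\le Ct^{1/2}$. Finitely many iterations of the last inequality therefore show that $M_1\le C$. Now \eqref{M2} and Lemma \ref{L:basic}(3) give $\|rM_2(r)\|_*\le C$.

It remains to estimate the mean oscillation of $\nabla h$ on $\Omega\cap B_r(x)$ for small $r$. If $\delta(x)\ge2r$, it is at most $CrM_2(r)$. Otherwise, every $y\in\Omega\cap B_r(x)$ can be joined to one fixed point $x_r$ by a path of length at most $Cr$, along which $\delta$ is at least a constant times the sum of $\delta(y)$ and the arc length. Hence
$$
|\nabla h(y)-\nabla h(x_r)|\le C\int_{c'\delta(y)}^{Cr}M_2(t)\,dt .
$$
By Minkowski's inequality, the mean oscillation is at most $C\int_0^{Cr}M_2(t)(t/r)^{1/2}dt$. In both cases it is at most $C\K(tM_2(t))(r)$, and the lemma follows.
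\end{proof}

\section{The Proof of Theorem \ref{T2}}\label{s:T2}
Assume that $\|u\|_\V=\|v\|_\V=1$. Every function said below to lie in $\X$ or in $L^2$ has norm at most $C$ there. By \eqref{H1}, $w=[u,v]\in L^2$.

\medskip\noindent\textbf{Step 1: (The gradient of $v\cdot\nabla\rho$)}
Let $y$ and $z$ be vector fields with components in $\mathcal H$. By Lemma \ref{L:young}, $y_k\nabla z_j=A^{kj}+\nabla Q^{kj}$ with $A^{kj}\in\X$. Taking traces in two ways, we get
$$
y\cdot\nabla z_j-y_j\dv z=A^{kj}_k-A^{jk}_k+\p_k(Q^{kj}-Q^{jk}).
$$
The last term is divergence-free by antisymmetry. So if $\dv z\in\X$, then $y\cdot\nabla z$ is the sum of a field in $\X$ and a divergence-free field in $L^2$.

Put $s_v=v\cdot\nabla\rho$. By \eqref{ids},
$$
\nabla s_v=v\cdot\nabla(\nabla\rho)+\nabla\rho\cdot\nabla v-\nabla\rho\ip\curl v .
$$
Apply the preceding observation to the first two terms. We find that $\nabla s_v$ is the sum of a field $f\in\X$ and a divergence-free field. On $\p\Omega$ we have $s_v=-c_v$, so $s_v+c_v\in H^1_0(\Omega)$. Therefore $\nabla s_v=\QQ\nabla s_v=\QQ f$, and Lemma \ref{L:schauder} gives
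\begin{equation}\label{sv}
\|\nabla(v\cdot\nabla\rho)\|_\X\le C\|v\|_\V .
\end{equation}

\medskip\noindent\textbf{Step 2: (The normal component of the bracket)}
Since the Hessian of $\rho$ is symmetric, \eqref{sv} gives
\begin{equation}\label{wn}
w\cdot\nabla\rho=u\cdot\nabla s_v-v\cdot\nabla s_u\in\X .
\end{equation}

\medskip\noindent\textbf{Step 3: (The remaining components)}
By \eqref{ids},
$$
w=u_k\nabla v_k-v_k\nabla u_k+u\ip\curl v-v\ip\curl u .
$$
So Lemma \ref{L:young} gives $w=A+\nabla Q$ with $A\in\X$ and $Q\in H^1$. On the other hand, $B=u\dv v-v\dv u$ lies in $\X$, and $w-B=\p_k(u_kv-v_ku)$ is divergence-free. Thus $\Delta Q=\dv(B-A)$.

Let $\nabla Q_1=\QQ(B-A)$, which lies in $\X$ by Lemma \ref{L:schauder}. Then $h=Q-Q_1$ is harmonic, and $w=A+\nabla Q_1+\nabla h$. By \eqref{wn}, $\nabla\rho\cdot\nabla h\in\X$. Lemma \ref{L:conj} shows that $\nabla h\in\X$, and hence $w\in\X$. \qed

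\medskip
Let $\chi\in C_c^\infty(\Omega)$. Then $\chi e_j\in\V$, and $[v,\chi e_j]=-\p_jv$ on any open set where $\chi=1$. So every $v\in\V$ is $C^1$ in $\Omega$, with local bounds in terms of $\|v\|_\V$.

\section{The Proof of Theorem \ref{T1}}\label{s:T1}

\subsection{A frame adapted to the boundary}

\begin{lemma}\label{L:frame}
There are fields $E_1,\dots,E_m\in\V$, with curl and divergence in $C^\infty(\overline\Omega)$, that span $\R^n$ at every point of $\overline\Omega$.
\end{lemma}

\begin{proof}
The fields in $\V$ are continuous on $\overline\Omega$. By compactness, it suffices to span $\R^n$ at one point $x_0$. If $x_0\in\Omega$, we use compactly supported fields.

Let $x_0\in\p\Omega$. For $k\in C^\mu(\p\Omega)$, put $\mathcal Nk=\nabla q$, where $\Delta q$ is constant and $\p_Nq=k$. The field $\mathcal N(1/|\nabla\rho|)$ lies in $\V$ and is transversal to $\p\Omega$.

Now let $e$ be a unit tangent vector at $x_0$. Let $\chi_r$ be a standard cut-off function at scale $r$ with $\chi_r(x_0)=1$, and put $k_r=\chi_r\,e\cdot N$. Since $N\in C^{1/2}$, we have $\|k_r\|_{L^\infty}\le Cr^{1/2}$ and $\|k_r\|_{C^{1/2}}\le C$. Hence $\|k_r\|_{C^{1/4}}\le Cr^{1/4}$. Proposition \ref{P:divcurl}(2), used with the H\"older exponent $\frac14$, gives $\|\mathcal Nk_r\|_{L^\infty}\le Cr^{1/4}$. So the tangent field $\chi_re-\mathcal Nk_r\in\V$ takes a value at $x_0$ arbitrarily close to $e$.
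\end{proof}

Define the dual frame $E^a=(\sum_bE_b\otimes E_b)^{-1}E_a\in C^\mu$. Then $\xi=(\xi\cdot E^a)E_a$ for every vector $\xi$.

\subsection{The flow of a field with regular vorticity}
Let $v\in C([0,T];L^2_\sigma)$ with $\|v(t)\|_\V\le R$ for all $t$. Then $v$ is continuous on $[0,T]\times\overline\Omega$. Its gradient is continuous in $x\in\Omega$ and locally bounded. By \eqref{sv}, $|v\cdot\nabla\rho|\le CR\rho$, so no trajectory reaches $\p\Omega$. Hence the flow maps $X(t,s)$, from time $s$ to time $t$, are volume-preserving $C^1$-diffeomorphisms of $\Omega$. We write $X(t)=X(t,0)$. By Theorem \ref{T2},
\begin{equation}\label{cab}
[v,E_a]=c_a^bE_b,\qquad c_a^b:=[v,E_a]\cdot E^b,\qquad \|c_a^b(t)\|_\X\le C\|v(t)\|_\V .
\end{equation}
Put $\kappa(t)=\max_{a,b}\|c_a^b(t)\|_{L^\infty}$.

\begin{proposition}\label{P:flow}
For all $s,t\in[0,T]$,
\begin{equation}\label{lip}
\|DX(t,s)\|_{L^\infty}\le C\exp\Big(C\Big|\int_s^t\kappa\Big|\Big).
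\end{equation}
If $RT\le1$, then $\|DX(t)\|_\X+\|DX(t)^{-1}\|_\X\le C$.
\end{proposition}

\begin{proof}
For every $C^1$ field $E$,
\begin{equation}\label{lie}
\p_t\big(DX^{-1}\,E\circ X\big)=DX^{-1}\,[v,E]\circ X .
\end{equation}
So the fields $Y_a=DX^{-1}\,E_a\circ X$ satisfy
\begin{equation}\label{Y}
\p_tY_a=(c_a^b\circ X)\,Y_b,\qquad Y_a(0)=E_a,\qquad DX^{-1}=Y_a\otimes(E^a\circ X).
\end{equation}
Gronwall's inequality bounds $DX(t)^{-1}$. The same argument applies from any initial time, and in either direction of time. Since $X(s,t)$ is the inverse of $X(t,s)$, this proves \eqref{lip}. In particular, the flow maps extend to bi-Lipschitz homeomorphisms of $\overline\Omega$.

Now let $RT\le1$. For each fixed $r$, \eqref{Y}, Lemma \ref{L:basic}(1) and Gronwall's inequality give
$$
\sum_a\Theta_{Y_a(t)}(r)\le C\sum_a\Theta_{E_a}(r)+C\sum_{a,b}\int_0^t\Theta_{c_a^b(s)\circ X(s)}(r)\,ds .
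$$
Take the norm $\|\cdot\|_*$, and use \eqref{cab} and Lemma \ref{L:basic}(2). This bounds $Y_a$ in $\X$, and hence $DX^{-1}$ as well. Finally, $\det DX=1$, so the entries of $DX$ are polynomials in those of $DX^{-1}$.
\end{proof}

\subsection{Uniqueness of the solution}
The usual energy estimate for a difference of solutions requires a bound on $\nabla u$. We replace it by a duality argument that uses only the flow.

\begin{lemma}\label{L:dual}
Let $v$ be a bounded divergence-free field on $[0,T]\times\Omega$, with $\nabla v$ continuous in $x$ and locally bounded, whose trajectories stay in $\Omega$. Suppose that $|DX(t,s)(x)^{-1}|\le\Lambda(x)$ for all $s,t$. Let $w\in C([0,T];L^2_\sigma)$ solve
$$
\p_tw+\PP(v\ip\curl w+f)=0,\qquad \curl w,\ f\in L^\infty(0,T;L^2).
$$
Then
$$
\|w(t)\|_{L^2}\le\|\Lambda w(0)\|_{L^2}+\int_0^t\|\Lambda f(s)\|_{L^2}\,ds .
$$\end{lemma}

\begin{proof}
Fix $t$ and a smooth, compactly supported, divergence-free field $\xi_t$. Let $\xi(s)$ be its push-forward under $X(s,t)$. This field is continuous and divergence-free, and it is supported in a fixed compact subset of $\Omega$. For smooth $\varphi(x)$, changing variables and integrating by parts gives
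$$
\frac d{ds}\int\xi\cdot\varphi=\int(\xi\cdot\nabla v)\cdot\varphi+\xi\cdot(v\cdot\nabla\varphi)=\int(v\ip\curl\varphi)\cdot\xi .
$$
Let the subscript $\epsilon$ denote mollification in space. For small $\epsilon$ we have $\xi_\epsilon\in L^2_\sigma$, so
$$
\frac d{ds}\int\xi\cdot w_\epsilon=\int(v\ip\curl w_\epsilon)\cdot\xi-\int(v\ip\curl w+f)\cdot\xi_\epsilon .
$$
Letting $\epsilon\to0$, we obtain
$$
\int w(t)\cdot\xi_t=\int w(0)\cdot\xi(0)-\int_0^t\!\!\int f\cdot\xi .
$$
Since $|\xi(s,x)|\le\Lambda(x)\,|\xi_t(X(t,s)(x))|$ and the flow preserves volume, the lemma follows by duality.
\end{proof}

Suppose that $u$ and $u'$ solve
\begin{equation}\label{lin}
\p_tu+\PP(v\ip\curl u)=0,\qquad \p_tu'+\PP(v'\ip\curl u')=0 .
\end{equation}
Then $w=u-u'$ solves the equation of Lemma \ref{L:dual} with $f=(v-v')\ip\curl u'$. If $\|v(t)\|_\V\le R$ and $RT\le1$, then $\Lambda$ can be taken constant by \eqref{lip}. Hence
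\begin{equation}\label{stab}
\|u(t)-u'(t)\|_{L^2}\le C\|u(0)-u'(0)\|_{L^2}+C\int_0^t\|\curl u'\|_{L^\infty}\|v-v'\|_{L^2}\,ds .
\end{equation}
Taking $v=u$ and $v'=u'$, we see that part (2) of Theorem \ref{T1} follows from part (1) and Gronwall's inequality.

\subsection{Existence of solutions}
Let $RT\le1$, and let $\mathcal B$ be the set of $v\in C([0,T];L^2_\sigma)$ with $\|v(t)\|_\V\le R$ for all $t$. By Lemma \ref{L:basic}(4), $\mathcal B$ is complete in the metric of $C([0,T];L^2)$. Given $v\in\mathcal B$ with flow $X$, define $u$ by Weber's formula:
$$
u(t)=\PP\tilde u(t),\qquad \tilde u(t)=\big(DX^{-T}u_0\big)\circ X^{-1}.
$$
The exterior derivative commutes with pull-back by $C^1$ maps, so
\begin{equation}\label{cauchy}
\curl u(t)=\curl\tilde u(t)=\big(DX^{-T}\omega_0\,DX^{-1}\big)\circ X^{-1}.
\end{equation}
Proposition \ref{P:flow} and Lemma \ref{L:basic} now give $\|u(t)\|_\V\le C_1R_0$, where $C_1$ depends only on $\Omega$ and $\X$. We choose $R=C_1R_0$.

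Let $\xi$ be smooth, compactly supported and divergence-free. Then $\int u\cdot\xi=\int u_0\cdot DX^{-1}\xi\circ X$, and $[v,\xi]=\p_k(v_k\xi-\xi_kv)$. By \eqref{lie},
$$
\frac d{dt}\int u\cdot\xi=\int\tilde u\cdot[v,\xi]=-\int(v\ip\curl u)\cdot\xi .
$$
So $u$ solves the first equation in \eqref{lin}, with $u(0)=u_0$. In particular it is Lipschitz in time with values in $L^2$, and $u\in\mathcal B$.

By \eqref{stab}, the map $v\mapsto u$ has Lipschitz constant at most $CRT$ on $\mathcal B$. It is a contraction when $T=c/R_0$ with $c$ small. Its fixed point solves \eqref{eulerP}, and Proposition \ref{P:flow} gives the assertions about the flow. This proves part (1).

\subsection{Continuation of solutions}
Assume (B). Let $u$ be the maximal solution, and put $\omega=\curl u$ and $Z(t)=e+\|u(t)\|_\V$. By \eqref{eulerP}, $\|u\|_{L^2}$ is conserved; we allow the constants to depend on it.

The domain also satisfies (A), and the frame of Lemma \ref{L:frame} serves in both settings. Theorem \ref{T2} with $\X=\D$ therefore gives
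\begin{equation}\label{log}
\kappa\le C(1+\|\omega\|_\D)\le C(1+\|\omega\|_{L^\infty})\log Z .
\end{equation}
For the last step we used $\Theta_\omega(r)\le\min\{\|\omega\|_{L^\infty},CZr^\gamma\}$, and split the integral at $r=Z^{-1/\gamma}$.

Put $\omega_{ab}=\omega(E_a,E_b)$. By \eqref{cauchy}, $\omega_{ab}\circ X=\omega_0(Y_a,Y_b)$. So \eqref{Y} yields
$$
\omega_{ab}(t)=\omega_{ab}(0)\circ X(0,t)+\int_0^t\big(c_a^d\omega_{db}+c_b^d\omega_{ad}\big)(s)\circ X(s,t)\,ds .
$$
By \eqref{cab} and Lemma \ref{L:basic}(1), the expression in parentheses has $C^\gamma$ norm at most $C(\kappa+\|\omega\|_{L^\infty})Z$. With $I(t)=\int_0^t\kappa$, the bound \eqref{lip} gives
$$
Z(t)e^{-CI(t)}\le CZ(0)+C\int_0^t(\kappa+\|\omega\|_{L^\infty})\,Ze^{-CI}\,ds .
$$
By Gronwall's inequality and \eqref{log},
$$
\log Z(t)\le\log(CZ(0))+C\int_0^t(1+\|\omega\|_{L^\infty})\log Z\,ds .
$$
If $T^*$ and $\int_0^{T^*}\|\omega\|_{L^\infty}dt$ are both finite, then $Z$ stays bounded. Part (1) then continues the solution past $T^*$, a contradiction. \qed

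\section{The Proof of Theorem \ref{T3}}\label{s:T3}

\subsection{A corrugated wall}
Let $a_0=1$ and $\lambda_0=0$. For $k\ge1$, let $\lambda_k=2^k$ and $a_k\ge0$, with $\sum_{k\ge1}a_k\le\frac12$. For $z=y_1+iy_2$ with $y_2\ge0$, define
$$
\Phi(z)=z+\sum_{k\ge1}\frac{a_k}{i\lambda_k}e^{i\lambda_kz},\qquad J=|\Phi'|^2,\qquad \sigma(y_1,y_2)=\int_0^{y_1}J(y,y_2)\,dy .
$$
Since $|\Phi'-1|\le\frac12$, the map $\Phi$ is bi-Lipschitz and $\frac14\le J\le\frac94$. If $\mu$ is regular and $a_k\le C\mu(2^{-k})$, then $\Phi'\in C^\mu$, because $\sum_ka_k\min\{1,2^kr\}\le C\mu(r)$.

Expand $J=\sum_{j,k}a_ja_ke^{i(\lambda_j-\lambda_k)y_1}e^{-(\lambda_j+\lambda_k)y_2}$. For $j\ne k$ we have $\lambda_j+\lambda_k\le3|\lambda_j-\lambda_k|$, so the off-diagonal terms contribute a bounded amount to $\p_2\sigma$. Therefore
\begin{equation}\label{sig}
\p_2\sigma=-y_1S(y_2)+O(1),\qquad S(y_2)=2\sum_{k\ge1}\lambda_ka_k^2e^{-2\lambda_ky_2}.
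\end{equation}
We use the coordinates $y$ given by $x_1+ix_2=\Phi(y_1+iy_2)$ and $x_3=y_3$.

\subsection{The periodic channel}\label{ss:channel}
We prove part (1). Take $a_k=\varepsilon\min\{\mu(2^{-k}),2^{-k/2}\}$ with $\varepsilon$ small. Let $\Omega$ be the region $0<y_2<1$, with period $2\pi$ in $x_1$ and $x_3$. It is of class $C^{1,\mu}$ and of class $C^{1,1/2}$. The hypothesis says that $\sum_k2^k\mu(2^{-k})^2=\infty$. So $\sum_k\lambda_ka_k^2=\infty$, while the terms of this series are bounded. Hence
\begin{equation}\label{S}
S(y_2)\to\infty\quad\text{as }y_2\to0,\qquad S(y_2)\le C\log(2/y_2).
\end{equation}

\medskip\noindent\textbf{Step 1: (An explicit solution)}
The planar field $V$ defined by $V_1-iV_2=1/\Phi'$ is curl-free, divergence-free and tangent to the walls. Its trajectories satisfy $\dot y_1=1/J$ and $\dot y_2=0$. So its flow is $(y_1,y_2)\mapsto(y_1^t,y_2)$, where
$$
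\sigma(y_1^t,y_2)=\sigma(y_1,y_2)+t .
$$
Differentiating and using \eqref{sig}, we find that $\p_1y_1^t$ is bounded, and that
\begin{equation}\label{shear}
J(y_1^t,y_2)\,\p_2y_1^t=(y_1^t-y_1)S(y_2)+O(1),\qquad \tfrac49|t|\le|y_1^t-y_1|\le4|t| .
\end{equation}

Let $u_3$ be the function $\sin x_1$ transported by $V$, that is, $u_3(t)=\sin\operatorname{Re}\Phi(y_1^{-t}+iy_2)$. Then $u=(V_1,V_2,u_3)$ solves \eqref{euler} with $p=-|V|^2/2$. Its initial vorticity is $(0,-\cos x_1,0)$, and its vorticity vector has length $|\nabla u_3|$. Moreover,
$$
\p_{y_2}u_3=\cos(\operatorname{Re}\Phi)\,\big(\operatorname{Re}\Phi'\;\p_2y_1^{-t}-\operatorname{Im}\Phi'\big),
$$
where $\Phi$ and $\Phi'$ are evaluated at $y_1^{-t}+iy_2$. For each $t>0$ and each $y_2$, we can choose $y_1$ so that the cosine equals $1$. By \eqref{S} and \eqref{shear}, $\curl u(t)$ is unbounded for every $t>0$.

On the other hand, for $s,t\in[0,1]$, both $\curl u$ and the Jacobian matrices $DX(t,s)^{\pm1}$ of the three-dimensional flow are bounded by $\Lambda=C\log(2/y_2)$. In particular $u_3\in H^1$, and $u$ satisfies \eqref{eulerP}.

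\medskip\noindent\textbf{Step 2: (There is no better solution)}
Suppose that $u'$ is a bounded-vorticity solution with the same data, on $[0,T]$ with $T\le1$. By Proposition \ref{P:divcurl}(2), $w=u-u'$ is bounded. Apply Lemma \ref{L:dual} with $v=u$ and $f=w\ip\curl u'$, and split $\Omega$ at $y_2=\epsilon$. This gives
$$
\|w(t)\|_{L^2}\le C\int_0^t\|\Lambda w\|_{L^2}\,ds\le C\epsilon^{1/4}+C\log\frac2\epsilon\int_0^t\|w\|_{L^2}\,ds .
$$
Hence $\|w(t)\|_{L^2}\le C\epsilon^{1/4}(2/\epsilon)^{Ct}$. Letting $\epsilon\to0$, we conclude that $u'=u$ for small $t>0$. This contradicts Step 1. \qed

\subsection{A bounded domain in $\R^3$}
We prove part (2). Take $a_k=\varepsilon2^{-\alpha k}$ for $k\ge1$, and let $P$ be the point $y=0$. Let $\Omega$ be a bounded $C^{1,\alpha}$-domain, diffeomorphic to a ball, that coincides with $\{y_2>0\}$ near $P$. Let $\tau=\p x/\p y_1$ at $P$.

Suppose that $u$ is a bounded-vorticity solution with data as in the theorem. By Proposition \ref{P:divcurl}(2), $u$ is continuous on $[0,T]\times\overline\Omega$. We work near $P$, and fix $0<\epsilon<1-2\alpha$.

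\medskip\noindent\textbf{Step 1: (Regularity in the coordinates $y$)}
Put $U_j=u\cdot\p x/\p y_j$. Then $\curl_yU$ is bounded, $U_2=0$ on $\{y_2=0\}$, and
$$
\dot y=(U_1/J,\ U_2/J,\ U_3),\qquad \p_1U_1+\p_2U_2+J\p_3U_3=0 .
$$
Reflect $U_1$, $U_3$ and $J$ evenly in $y_2$, and $U_2$ oddly. In a small ball, we can write $U=\bar U+\nabla q$, with $\bar U\in W^{1,p}$ for every $p<\infty$. Then
$$
\p_1^2q+\p_2^2q+\p_3(J\p_3q)\in L^p .
$$
Since $J$ does not depend on $y_3$, difference quotients in $y_3$ give $\p_3q\in H^1_{\rm loc}$, and the equation then gives $q\in H^2_{\rm loc}$. Since $J$ is continuous, the $L^p$ theory \cite[Chapter 9]{GT} gives $q\in W^{2,p}_{\rm loc}$. Thus $U\in C^{1-\epsilon}$ near $P$, uniformly in $t$.

\medskip\noindent\textbf{Step 2: (Isolating the drift)}
Put
$$
\beta(y_2)=\int_0^{y_2}S=\sum_{k\ge1}a_k^2\big(1-e^{-2\lambda_ky_2}\big)\ge c\,y_2^{2\alpha},\qquad s=\sigma+y_1\beta(y_2).
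$$
Then $\p_1s=J+\beta$, and $\p_2s$ is bounded by \eqref{sig}. So $(s,y_2,y_3)$ are bi-Lipschitz coordinates, smooth for $y_2>0$. Let $U^0(t,s,y_3)$ be the boundary value of $U_1$. By Step 1, the velocity components in these coordinates satisfy
\begin{equation}\label{us}
u^s=U^0\,(1+\beta/J)+O(y_2^{1-\epsilon}),\qquad u^2=O(y_2^{1-\epsilon}).
\end{equation}

In the same coordinates, the $2$-form $\omega=\curl u$ has bounded components. The equations $d\omega=0$ and $\p_t\omega+d(u\ip\omega)=0$ contain
$$
\p_2\omega_{s3}=\p_s\omega_{23}-\p_3\omega_{2s},\qquad
\p_2(u^s\omega_{s3}+u^2\omega_{23})=\p_3(u\ip\omega)_2-\p_t\omega_{23}.
$$
Let $\varphi(t,s,y_3)$ be a test function of small support in $t>0$, and write $\langle f\rangle_r=\int_{\{y_2=r\}}\varphi f\,ds\,dy_3\,dt$. Test the first equation against a mollification of $\varphi U^0$ at scale $r$, and the second against $\varphi$. For almost all $r'<r$, we get
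$$
|\langle U^0\omega_{s3}\rangle_r-\langle U^0\omega_{s3}\rangle_{r'}|+|\langle u^s\omega_{s3}\rangle_r-\langle u^s\omega_{s3}\rangle_{r'}|\le Cr^{1-\epsilon}.
$$
Subtract the two differences, use \eqref{us}, and let $r'\to0$. This gives $\beta(r)\,|\langle U^0J^{-1}\omega_{s3}\rangle_r|\le Cr^{1-\epsilon}$. Since $1-\epsilon>2\alpha$,
\begin{equation}\label{zero}
\langle U^0J^{-1}\omega_{s3}\rangle_r\to0\qquad\text{as }r\to0\text{ outside a null set}.
\end{equation}

\medskip\noindent\textbf{Step 3: (The contradiction)}
At $t=0$ and $x=P$, the values $c_0$ of $U^0/J$ and $c_1$ of $\omega_{s3}$ are nonzero multiples of $u_0(P)\cdot\tau$ and $\omega_0(P)\cdot N(P)$, respectively. So $c_0c_1\ne0$. Take $\varphi=\varphi_1(t)\varphi_2(s,y_3)$, where both factors are nonnegative with integral $1$.

First choose the support of $\varphi_2$ small. Because $\omega$ is bounded and $U^0/J$ is continuous, $\langle U^0J^{-1}\omega_{s3}\rangle_r$ is then close to $c_0\langle\omega_{s3}\rangle_r$, provided that $r$ is small and $\varphi_1$ is supported near $0$. Also, $\int\varphi_2\,\omega_{s3}$ is close to $c_1$ at $t=0$, $y_2=0$.

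After an integration by parts, $\int\varphi_2\,\omega_{s3}$ involves only $U_3$ and $U_1/\p_1s$. It is therefore continuous in $(t,y_2)$. Choosing the support of $\varphi_1$ closer to $0$, we find that $\langle U^0J^{-1}\omega_{s3}\rangle_r$ stays close to $c_0c_1$ for all small $r$. This contradicts \eqref{zero}.

\medskip\noindent\textbf{Step 4: (Existence of such data)}
The two conditions on $u_0$ say that two linear functionals do not vanish. So it suffices to show that neither functional is identically zero on the fields $\PP\zeta$ with $\zeta$ smooth. This is clear for the vorticity, since $\curl\PP\zeta=\curl\zeta$.

For the velocity, choose $\psi\in C_c^\infty(\R^3)$ with $N(P)\times\nabla\psi(0)=\tau$, and put $\zeta_r(x)=N(P)\times(\nabla\psi)((x-P)/r)$. This field is divergence-free. As in Lemma \ref{L:frame}, $\|\zeta_r\cdot N\|_{C^{\alpha/2}(\p\Omega)}\le Cr^{\alpha/2}$. By Lemma \ref{L:schauder}(2), $(\PP\zeta_r)(P)\to\tau$ as $r\to0$. \qed

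\appendix
\section{Proofs of the lemmas in Section \ref{s:prelim}}\label{app}

\begin{proof}[Proof of Lemma \ref{L:mod}]
Set
$$
\mu(r)=r^{3/4}+\int_0^1\mu_\Omega(t)\min\big\{(r/t)^{1/4},(r/t)^{3/4}\big\}\,\frac{dt}t .
$$
This is a regular modulus, with $\theta_1=\frac14$ and $\theta_2=\frac34$. Since $\mu_\Omega$ is nondecreasing and bounded, $\mu_\Omega\le C\mu$. Up to the term $r^{1/4}$, the function $\mu(r)/r^{1/2}$ is the multiplicative convolution of $\mu_\Omega(r)/r^{1/2}\in L^2(dr/r)$ with $\min\{r^{1/4},r^{-1/4}\}$. This kernel lies in $L^1(dr/r)$ and in $L^2(dr/r)$. So $\mu(r)/r^{1/2}$ is bounded and lies in $L^2(dr/r)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:basic}]
For (1), write $fg-\bar f\bar g=f(g-\bar g)+\bar g(f-\bar f)$, where the bars denote averages. For (2), $X$ maps $\Omega\cap B_r(x)$ into $\Omega\cap B_{Kr}(X(x))$, so $\Theta_{f\circ X}(r)\le CK^{n/2}\Theta_f(Kr)$. For (3), $\K$ is a multiplicative convolution with an integrable kernel, and $\K\nu\le C\nu$ by the choice of $\theta$. For (4), each $\Theta_f(r)$ is a supremum of weakly lower semicontinuous seminorms, and we apply Fatou's lemma.
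\end{proof}

\begin{proof}[Proof of Lemma \ref{L:schauder}]
We follow Campanato's method \cite[Chapter 5]{GM}. In case (1), let $\nabla q=\QQ f$ with $q\in H^1_0$, and put $k=0$. In case (2), put $f=0$. Let $L=\|f\|_\D+\|k\|_{C^\mu}$, so that $\|\nabla q\|_{L^2}\le CL$. Write $\vartheta=\Theta_{\nabla q}$, and let $M(r)$ be the supremum of the quadratic means of $|\nabla q|$ over the sets $\Omega\cap B_r(x)$.

Flatten the boundary locally by subtracting its graph function from the last coordinate. The equation becomes $\dv(a\nabla q-g)=0$, with $q=0$ or $(a\nabla q-g)\cdot e_n=0$ on $\{y_n=0\}$. The matrix $a$ is uniformly elliptic, with modulus of continuity $C\mu$. In case (1), $g$ is the transform of $f$. In case (2), $g$ is $e_n$ times the boundary datum, extended independently of $y_n$. In both cases the mean oscillation of $g$ at scale $r$ is at most $C(\Theta_f(r)+\mu(r)L)$.

Fix $B^+=B_r(y)\cap\{y_n>0\}$, with center $y$ in the closed half-space. Let $z$ solve the same problem in $B^+$, with $a$ frozen at $y$ and $g$ replaced by its average, and with $z=q$ on the spherical part of the boundary. By the energy estimate, the quadratic mean of $|\nabla q-\nabla z|$ over $B^+$ is at most
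$$
C\big[\Theta_f(r)+\mu(r)(L+M(r))\big].
$$
Next, subtract from $z$ the affine function with the same mean value and mean gradient. The remaining boundary datum is affine or constant, and it is controlled by the mean oscillation of $\nabla z$. The estimates for constant coefficients therefore bound $r|\nabla^2z|$ on $B^+\cap B_{r/4}(y)$ by $C$ times the mean oscillation of $\nabla z$ on $B^+$. Interior balls are treated in the same way. Returning to $\Omega$, we obtain, for small $\lambda$ and $r\le r_0$,
$$
\vartheta(\lambda r)\le C\lambda\,\vartheta(r)+C_\lambda\big[\Theta_f(r)+\mu(r)(L+M(r))\big],\qquad M(\lambda r)\le M(r)+C_\lambda\vartheta(r).
$$

Fix $\lambda$ with $C\lambda\le\lambda^\theta\le\frac12$, and put $r_j=\lambda^jr_0$. Summing the two inequalities gives
$$
M(r_{l+1})\le CL+C\sum_{j\le l}\mu(r_j)M(r_j).
$$
Since $\sum_j\mu(r_j)<\infty$, the discrete Gronwall inequality gives $\|\nabla q\|_{L^\infty}\le CL$. Iterating the inequality for $\vartheta$, we then get
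$$
\vartheta(r)\le CL\,r^\theta+C\,\K(\Theta_f+L\mu)(r).
$$
Both assertions now follow from Lemma \ref{L:basic}(3).
\end{proof}

\end{document}
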